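# Layer Potentials for Elliptic Systems with Arbitrary Measurable Coefficients in Lipschitz Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop the $L^2$ method of layer potentials for complex elliptic systems with lower order terms whose coefficients are merely bounded and measurable. No smoothness, periodicity, transversal independence or Carleson condition is needed once the estimates are averaged over translates of the boundary. In this sense, the single and double layer potentials of every such system satisfy $L^2$ nontangential maximal function estimates. The Kato square root estimate is a special case. The regularity and Neumann estimates hold for all small $L^\infty$ perturbations of Hermitian coefficients, in graph domains and in bounded Lipschitz domains. In homogenization, this gives uniform mean-square estimates for stationary media without any mixing assumption, and uniform large-scale estimates for media periodic in one direction.

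**Key words:** Layer potential; Kato square root problem; elliptic homogenization; Lipschitz domains.

## 1. Introduction and main results

The $L^2$ theory of boundary value problems with rough coefficients has developed along two main lines. In the first, the coefficients are independent of a variable transversal to the boundary. Real symmetric equations were treated by D. Jerison and C. Kenig [11] and by C. Kenig and J. Pipher [12]. After the solution of the Kato problem [6], complex perturbations were handled in [1, 4], and A. Rosén [18] bounded the layer potentials of all such systems. Small Carleson perturbations are also allowed [3, 10].

In the second line, the coefficients are periodic. C. Kenig and Z. Shen proved uniform estimates for real symmetric equations [14] and systems [15], and Q. Xu, P. Zhao and S. Zhou [21] included lower order terms. Z. Shen and J. Zhuge [19] recently obtained large-scale estimates for real symmetric periodic equations without smoothness.

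For a fixed boundary, some condition on the coefficients is necessary [7]. In this paper we show that, on average over the position of the boundary, layer potentials need only ellipticity. We consider
$$\mathcal L=-\operatorname{div}\big[A\nabla+V\big]+B\nabla+c .$$

### 1.1. Basic assumptions

Let $d\ge2$, $m\ge1$, $N=m(d+1)$ and $X=(x,t)\in\mathbb R^{d-1}\times\mathbb R$. For $u$ with values in $\mathbb C^m$, set
$$Du=(u,\nabla_xu,\partial_tu)\in\mathbb C^N,\qquad \mathbf A=\begin{pmatrix}c&B\\V&A\end{pmatrix},$$
so that $\mathcal L=D^*\mathbf AD$. Our standing assumption is that $\mathbf A$ is measurable and
$$|\mathbf A(X)|\le\mu^{-1},\qquad \operatorname{Re}\mathbf A(X)y\cdot\bar y\ge\mu|y|^2\quad\text{for }y\in\mathbb C^N. \tag{1.1}$$
The operators $\mathcal L_\varepsilon$ of [21] satisfy (1.1) uniformly in $\varepsilon$ when their parameter $\lambda$, which we include in $c$, is large.

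For a Lipschitz domain $\Omega$, let $\delta(X)=\operatorname{dist}(X,\partial\Omega)$ and $B_X=B(X,\delta(X)/4)$. The nontangential maximal function is
$$(F)^*(P)=\sup\Big\{\Big(\frac1{|B_X|}\int_{B_X}|F|^2\Big)^{1/2}:\ X\in\Omega,\ |X-P|\le N_0\delta(X)\Big\},$$
where $N_0$ is large and depends on the Lipschitz constant $M$. As usual, other apertures and radii give equivalent $L^2(\partial\Omega)$ norms.

We study the regularity and Neumann problems
$$(\mathbf R)\quad \mathcal Lu=0\text{ in }\Omega,\qquad u=b\in H^1(\partial\Omega),$$
$$(\mathbf N)\quad \mathcal Lu=0\text{ in }\Omega,\qquad n\cdot(A\nabla u+Vu)=b\in L^2(\partial\Omega).$$
In either case $\|b\|_\partial$ is the norm in the indicated space. Solutions are always weak solutions in $H^1(\Omega)$.

For $\|\nabla\varphi\|_\infty\le M$, let $\Omega_h=\{t>\varphi(x)+h\}$. Functions on $\partial\Omega_h$ are identified with functions of $x$. The single layer potential $\mathcal S_hg\in H^1(\mathbb R^d)$ solves $\mathcal Lu=g\,dS|_{\partial\Omega_h}$. The double layer potential $\mathcal D_hw$ is the solution in $H^1(\mathbb R^d\setminus\partial\Omega_h)$ which has jump $w$ and whose conormal derivative has no jump. These definitions do not require pointwise bounds on a fundamental solution.

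### 1.2. Main results

**Theorem 1.1 (layer potentials).** *Assume (1.1). For every interval $I$ with $|I|\ge1$,*
$$\frac1{|I|}\int_I\Big(\|(D\mathcal S_hg)^*\|^2_{L^2(\partial\Omega_h)}+\|(D\mathcal D_hw)^*\|^2_{L^2(\partial\Omega_h)}\Big)dh\le C\big(\|g\|_{L^2}^2+\|w\|_{H^1}^2\big).$$
*The maximal functions may be taken from either side, and $C$ depends only on $\mu,d,m,M$.*

**Theorem 1.2 ($L^2$ regularity and Neumann problems).** *Fix one of the problems $(\mathbf R)$, $(\mathbf N)$. Let $\mathbf A_0$ satisfy (1.1) and one of the following conditions:*

*(i) $\mathbf A_0=\mathbf A_0^*$;*

*(ii) $\mathbf A_0$ is independent of $t$, and its solutions in $\Omega_0$ satisfy $\|(Du)^*\|_{L^2}\le C_0\|b\|_\partial$.*

*Then there is $\epsilon_0>0$ such that, if $\|\mathbf A-\mathbf A_0\|_\infty\le\epsilon_0$, the solutions $u_h$ for $\mathbf A$ in $\Omega_h$ with datum $b$ satisfy*
$$\frac1{|I|}\int_I\|(Du_h)^*\|^2_{L^2(\partial\Omega_h)}\,dh\le C\|b\|_\partial^2\qquad\text{whenever }|I|\ge1.$$
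*Here $\epsilon_0$ and $C$ depend only on $\mu,d,m,M$, and on $C_0$ in case (ii).*

In bounded domains the lower order terms may be arbitrary.

**Theorem 1.3 (bounded domains).** *Let $\Omega$ be a bounded Lipschitz domain. Suppose that the leading matrix $A$ satisfies the bounds in (1.1), and that $|V|,|B|,|c|\le\kappa$. There is $\epsilon_0=\epsilon_0(\mu,d,m,M)>0$ with the following property. If $\|A-A^*\|_\infty\le\epsilon_0$, and $u_z$ is a measurable family of solutions of $(\mathbf R)$ or $(\mathbf N)$ in $\Omega+z$ with data $b(\cdot-z)$, then*
$$\int_{|z|<1}\|(Du_z)^*\|^2_{L^2(\partial\Omega+z)}\,dz\le C\Big(\|b\|_\partial^2+\sup_{|z|<1}\|u_z\|^2_{H^1(\Omega+z)}\Big),$$
*where $C$ depends only on $\mu,\kappa,d,m,\Omega$. If $\mathbf A$ satisfies (1.1), the last term may be omitted.*

The hypotheses of Theorems 1.1, 1.2(i) and 1.3 do not change when $\mathbf A$ is replaced by $\mathbf A(\cdot/\varepsilon)$. Hence their constants, and the corresponding constants in the next corollary, are independent of $\varepsilon$.

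**Corollary 1.4 (stationary coefficients).** *Let $\mathbf A$ be a random field which almost surely satisfies (1.1) and the hypotheses of one of Theorems 1.1–1.3, with deterministic constants. Suppose that its law is invariant under vertical translations, or under all translations in the case of Theorem 1.3. Then, in a fixed domain and for deterministic data, the corresponding potential or solution satisfies*
$$\mathbb E\,\|(Du)^*\|^2_{L^2(\partial\Omega)}\le C\|b\|_\partial^2 .$$
*For the layer potentials, $b$ stands for $g\in L^2$ or $w\in H^1$.*

Let $(F)^*_\varepsilon$ be the maximal function restricted to points with $\delta(X)\ge\varepsilon$, as in [19].

**Corollary 1.5 (periodicity in one direction).** *In Theorem 1.1 or 1.2, suppose also that $\mathbf A(x,t+\varepsilon)=\mathbf A(x,t)$, where $0<\varepsilon\le1$. Then for every $h$,*
$$\|(Du_h)^*_\varepsilon\|^2_{L^2(\partial\Omega_h)}+\frac1\varepsilon\int_{\Omega_h\cap\{\delta<\varepsilon\}}|Du_h|^2\le C\|b\|_\partial^2,$$
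*where $u_h$ is the potential or solution, and $C$ is independent of $\varepsilon$ and $h$.*

### 1.3. Motivation and informal summary of results

The method of [15, 21] has three steps. One bounds the layer potentials by comparison with constant coefficients, proves Rellich estimates, and applies a continuity argument in the spirit of [20]. Each step meets an obstacle here.

*There is no homogenized operator.* We attach an effective matrix to every dyadic cube and show that the squared errors satisfy a Carleson packing condition in $\mathbb R^d$ (Theorem 3.1). This is a condition on volume, which is why an integration in $h$ appears. The proof combines the stopping-time and sector argument of [6] with the oscillating test functions of F. Murat and L. Tartar [17]. Effective matrices on cubes are central to the coarse-graining theory of S. Armstrong and T. Kuusi [2]. The use of homogenization in place of a Carleson condition on the coefficients appears, for locally periodic examples, in [8].

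*The boundary operators do not preserve data independent of $h$.* We therefore regard the data on all hyperplanes $\{t=h\}$ as one function of $(x,h)$. We prove that the Calderón projectors are bounded on a Hilbert space $\mathcal X$ of such functions, which have half a derivative in $h$ (Theorem 4.1). We use the first-order formulation of [4].

*The usual Rellich identity contains $\partial_t\mathbf A$.* We use an identity in which the derivative falls on the data instead (Lemma 5.2). The half derivative in $\mathcal X$ is exactly what is needed to estimate it. Half derivatives in time play a similar role in parabolic problems; see [5].

**Remark 1.6.** If $\mathbf A$ is independent of $t$, the integrands in Theorems 1.1 and 1.2 are independent of $h$. We then recover, under (1.1), the corresponding estimates of [4, 18].

For example, take $\varphi=0$, $\mathbf A=\operatorname{diag}(1,a(x),1)$ and $L=-\operatorname{div}_xa\nabla_x$. Then $\mathcal D_0w=\pm\frac12e^{-|t|\sqrt{1+L}}w$, and Theorem 1.1 gives Kato's estimate $\|\sqrt{1+L}\,w\|_{L^2}\le C\|w\|_{H^1}$. We do not assume any of these results.

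**Remark 1.7.** The averaging cannot be removed. By [7, 12], the regularity estimate in Theorem 1.3 can fail for an individual $z$, even for real symmetric equations. Some restriction on $A-A^*$ is needed already for $t$-independent coefficients [13].

The exceptional set of translates in our theorems may depend on the datum. We do not treat the Dirichlet problem with data only in $L^2$.

### 1.4. Outline of the paper

Section 2 collects facts about Cauchy data and weak norms. Section 3 constructs the effective matrices. Section 4 is the core of the paper and proves Theorem 1.1. Section 5 contains the Rellich estimates and the proofs of the remaining results.

## 2. Preliminaries

The map $(x,t)\mapsto(x,t-\varphi(x))$ commutes with vertical translations. It transforms $\mathbf A$ by a congruence with a bounded, boundedly invertible matrix depending only on $x$. It therefore preserves the hypotheses of Theorems 1.1 and 1.2, and we assume $\varphi=0$.

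We write $\|\cdot\|$ for the $L^2$ norm on $\mathbb R^{d-1}$ or $\mathbb R^d$, and $\langle\cdot,\cdot\rangle$ for the pairing in $x$. The Fourier variable of $(x,t)$ is $\zeta=(\xi,\tau)$, and $\Lambda$ is the multiplier $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The scales $r,R$ run through $1,\frac12,\frac14,\dots$. We denote by $P_s$ the convolution in $\mathbb R^d$ with a standard even mollifier supported in $B(0,s)$, and by $p_s(\zeta)$ its symbol.

### 2.1. Cauchy data

Split $y\in\mathbb C^N$ as $(y_\parallel,y_\perp)$, where $y_\perp\in\mathbb C^m$ is the last component. Thus $D_\parallel u=(u,\nabla_xu)$ and $D_\parallel^*D_\parallel=\Lambda^2$. Put $Jy=(y_\parallel,-y_\perp)$. We also use the splitting $y=(y_0,y')$ corresponding to $(u,\nabla u)$.

For a field $Z$, define
$$Z^\Psi=(Z_\parallel,(\mathbf AZ)_\perp),\qquad Z^\Phi=((\mathbf AZ)_\parallel,Z_\perp).$$
By (1.1),
$$\operatorname{Re}Z^\Phi\cdot\overline{Z^\Psi}\ge\mu|Z|^2,\qquad\text{and hence}\quad |Z^\Psi|\approx|Z^\Phi|\approx|Z|. \tag{2.1}$$
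Write $\Psi u=(Du)^\Psi$ and $\Phi u=(Du)^\Phi$. The same objects for $\mathbf A^*$ are $\Psi^*$ and $\Phi^*$. If $\mathcal Lu=0$, then
$$\partial_t\Psi u=\Gamma\Phi u,\qquad\text{where}\quad\Gamma F=(D_\parallel F_\perp,D_\parallel^*F_\parallel). \tag{2.2}$$
Taking the Fourier transform in $x$, we obtain for $t$ in a closed interval $I$
$$|\widehat{\Psi u}(\xi,t)|\le\int_I\big(|I|^{-1}|\widehat{\Psi u}|+\langle\xi\rangle|\widehat{\Phi u}|\big)\,dt'. \tag{2.3}$$

Let $W$ be the space of $f=(D_\parallel w,g)$ with $w\in H^{1/2}$ and $g\in H^{-1/2}$, normed by $\|f\|_W=\|\Lambda^{-1/2}f\|$. For an $H^1$ solution in a slab, $\Psi u(t)$ is continuous in $W$ up to the boundary, and
$$\|\Psi u(t_2)-\Psi u(t_1)\|_W\le C\|Du\|_{L^2(t_1<t<t_2)}. \tag{2.4}$$
Indeed, we integrate (2.2) if $\langle\xi\rangle(t_2-t_1)\le1$. Otherwise we use (2.3) at both ends, with $|I|=1/\langle\xi\rangle$.

Let $\pi f=f_\parallel$ for the problem $(\mathbf R)$, and $\pi f=f_\perp$ for $(\mathbf N)$. By the Lax–Milgram lemma, $H^1$ solutions in $\{t>h\}$ satisfy
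$$\|Du\|_{L^2(t>h)}\approx\|\Psi u(h)\|_W\approx\|\pi\Psi u(h)\|_W. \tag{2.5}$$

For $f\in W$ there is likewise a unique solution $\mathcal C_hf\in H^1(\{t\ne h\})$ such that
$$\Psi\mathcal C_hf(h^+)-\Psi\mathcal C_hf(h^-)=f,\qquad \|D\mathcal C_hf\|\le C\|f\|_W.$$
Here $D$ is taken on each side separately. In particular, $\mathcal S_hg=-\mathcal C_h(0,g)$ and $\mathcal D_hw=\mathcal C_h(D_\parallel w,0)$. The field $D\mathcal C_hf\in L^2$ is analytic in $\mathbf A$. It is continuous in $h$, because translation of $\mathbf A$ is continuous locally in measure.

The Calderón projector $E_hf=\Psi\mathcal C_hf(h^+)$ projects $W$ onto the Cauchy data of solutions in $\{t>h\}$.

For $f=(D_\parallel w,g)$ and $f'=(D_\parallel w',g')$, set
$$\omega(f,f')=\langle w,g'\rangle-\langle g,w'\rangle .$$
Suppose that $G\in L^2$ vanishes near $\{t=h\}$, and that $v\in H^1(\mathbb R^d)$ solves $\mathcal L^*v=D^*G$. Integration by parts on both sides of the hyperplane gives
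$$\int_{\mathbb R^d}D\mathcal C_hf\cdot\bar G=\omega(f,\Psi^*v(h)). \tag{2.6}$$

**Lemma 2.1 (weighted energy estimate).** *Let $\rho_{r,h}=1+|t-h|/r$. There is $\beta_0\in(0,\frac12)$, depending only on $\mu,d,m$, such that for $0\le\beta\le\beta_0$ the solution of $\mathcal L^*v=D^*G$ satisfies*
$$\int|Dv|^2\rho_{r,h}^\beta\le C\int|G|^2\rho_{r,h}^\beta .$$

*Proof.* We follow Meyers [16]. The orthogonal projection $\Pi=D(1-\Delta)^{-1}D^*$ is a Mikhlin multiplier, and the weights $\rho_{r,h}^{1/2}$ are uniformly in $A_2$. By interpolation, the norm of $\Pi$ on $L^2(\rho_{r,h}^\beta)$ is at most $C^{2\beta}$. We have
$$Dv=\Pi\big[(I-\mu^3\mathbf A^*)Dv+\mu^3G\big],\qquad |I-\mu^3\mathbf A^*|^2\le1-\mu^4.$$
Thus the Neumann series converges in the weighted space for small $\beta$. ∎

### 2.2. Weak norms

Unless otherwise stated, $Q$ is a dyadic cube of $\mathbb R^d$ with side $\ell(Q)\le1$ and center $X_Q$, and $F_Q$ is the mean of $F$ over $Q$. For a cube $K$, the $H^{-1}(K)$ norm is dual to the norm $\|\nabla\eta\|$ on $H^1_0(K)$. Set
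$$[F]_Q=\ell(Q)^{-1}|Q|^{-1/2}\|F\|_{H^{-1}(7Q)}.$$
This quantity is bounded by a constant times the $L^2$ average of $F$ on $7Q$. By duality and bounded overlap,
$$\sum_{\ell(Q)=r}|Q|\,[F]_Q^2\le C\|\langle r\zeta\rangle^{-1}\hat F\|^2. \tag{2.7}$$

**Lemma 2.2.** *For $F\in L^2(\mathbb R^d)$, we have $\sum_Q|Q|\,[F-F_Q]_Q^2\le C\|F\|^2$.*

*Proof.* For $\ell(Q)=r$, write
$$F-F_Q=(F-P_rF)+\big(P_rF-(P_rF)_Q\big)-(F-P_rF)_Q .$$
We use (2.7) for the first term and Poincaré's inequality for the second. For the third we use duality, since step functions $G$ on the grid satisfy $\|\langle r\zeta\rangle^{1/4}\hat G\|\le C\|G\|$. The sum over $\ell(Q)=r$ is therefore at most
$$C\int\big(\langle r\zeta\rangle^{-1/2}|1-p_r|^2+|r\zeta|^2|p_r|^2\big)|\hat F|^2 .$$
These multipliers have a bounded sum over $r$. ∎

**Lemma 2.3 (Caccioppoli's inequality in a weak norm).** *If $u\in H^1(K)$ solves $\mathcal Lu=0$ in a cube $K$, then*
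$$\|Du\|_{L^2(\frac12K)}\le C\ell(K)^{-1}\|\Psi u\|_{H^{-1}(K)}.$$

*Proof.* Take concentric cubes $K'\subset K''\subset K$ whose boundaries are at distance $l$. Let $E',E''$ be the $L^2$ norms of $Du$ on them. Choose $\eta\ge0$ equal to $1$ on $K'$, supported in the cube halfway to $K''$, with $|\nabla\eta|\le C/l$. For $s<l/2$,
$$\int\eta\,\mathbf ADu\cdot\overline{Du}=\int\eta\,\mathbf ADu\cdot\overline{D(u-P_su)}+\int P_s\big(\eta(\mathbf ADu)_\parallel\big)\cdot\overline{D_\parallel u}+\int(\mathbf ADu)_\perp\cdot\overline{\eta P_s\partial_tu}.$$
By the equation, the first term is at most $C(s/l)E''^2$. The other two are at most $Cs^{-1}E''\|\Psi u\|_{H^{-1}(K)}$. Taking $s$ to be a small multiple of $l$ gives
$$E'\le\tfrac12E''+Cl^{-1}\|\Psi u\|_{H^{-1}(K)}.$$
The standard iteration over concentric cubes [9, Chapter V, Lemma 3.1] removes the first term. ∎

## 3. Effective coefficients on dyadic cubes

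**Theorem 3.1 (packing of homogenization errors).** *Assume (1.1). There are $N\times N$ matrices $\Theta_Q$ and numbers $\epsilon_Q>0$, with $|\Theta_Q|+\epsilon_Q\le C$, such that:*

*(i) $\sum_{Q\subset Q_0}\epsilon_Q^2|Q|\le C|Q_0|$ for every $Q_0$;*

*(ii) $|\Theta_Q-\Theta_{Q'}|\le C(\epsilon_Q+\epsilon_{Q'})$ if $\ell(Q')=2\ell(Q)$ and $3Q\cap3Q'\neq\emptyset$;*

*(iii) if $\mathcal Lv=0$ in $3Q$, and $\eta\in C_0^\infty(3Q)$ satisfies $|\nabla^j\eta|\le\ell(Q)^{-j}$ for $j\le2$, then*
$$\Big|\int\eta\,(\Phi v-\Theta_Q\Psi v)\Big|\le C\epsilon_Q|Q|^{1/2}\|Dv\|_{L^2(3Q)}.$$

*Proof.* We prove the theorem for $\mathcal L^*$, which is equivalent. For $p\in\mathbb C^N$, define
$$\gamma_Q(p)=\inf\big\{[\Psi u-p]_Q+[\Phi u-q]_Q:\ q\in\mathbb C^N,\ u\in H^1(7Q),\ \mathcal Lu=0\big\}.$$
This is a seminorm, and $|\gamma_Q|:=\sup_{|p|=1}\gamma_Q(p)\le C$. Set $\epsilon_Q=|\gamma_Q|+\ell(Q)$.

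*Step 1. Test solutions.* Let $\ell(Q_0)\le\ell_0$. Given $y=(y_0,y')\in\mathbb C^N$, solve $\mathcal Lu=0$ in $Q_0$ with boundary values $l=y_0+y'\cdot(X-X_{Q_0})$. Then $(|Du|^2)_{Q_0}\le C|y|^2$. By Poincaré's inequality, both $Dl$ and $(Du)_{Q_0}$ equal $y+O(\ell_0|y|)$. Testing with $u-l$ gives
$$\mu|(Du)_{Q_0}|^2\le\operatorname{Re}(\mathbf ADu\cdot\overline{Dl})_{Q_0}=\operatorname{Re}\,(\Phi u)_{Q_0}\cdot\overline{(\Psi u)_{Q_0}}+O(\ell_0|y|^2).$$
For small $\ell_0$, the linear map $y\mapsto(\Psi u)_{Q_0}$ is therefore bounded below, and hence invertible. So for each unit vector $p$ there is a solution $u$ in $Q_0$ with
$$(\Psi u)_{Q_0}=p,\qquad (|\Psi u|^2)_{Q_0}\le C_1^2. \tag{3.1}$$

*Step 2. Proof of (i).* It suffices to bound $\sum_{Q\subset Q_0}|\gamma_Q|^2|Q|$ when $\ell(Q_0)\le\ell_0$. Put $\delta=1/(12C_1^2)$. The seminorms on $\mathbb C^N$ of norm one form a compact set. We may thus fix one such seminorm $\nu$, and sum only over the cubes for which
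$$\big|\gamma_Q(y)-|\gamma_Q|\,\nu(y)\big|\le\delta|\gamma_Q||y|\quad\text{for all }y. \tag{3.2}$$
Choose a unit vector $p$ with $\nu(p)=1$. By the Hahn–Banach theorem, some linear functional dominated by $\nu$ equals $1$ at $p$. Its norm is at most one, so it is $y\mapsto y\cdot\bar p$. Hence $|y\cdot\bar p|\le\nu(y)$.

Take $u$ as in (3.1) and put $F=\Psi u$. Stop at the maximal dyadic cubes $Q\subset Q_0$ for which
$$\operatorname{Re}F_Q\cdot\bar p<\tfrac12\qquad\text{or}\qquad|F_Q|>1/(4\delta).$$
Let $O_1$ and $O_2$ be the unions of the stopping cubes of the two kinds. By (3.1),
$$|Q_0|\le\tfrac12|Q_0|+C_1|Q_0|^{1/2}|Q_0\setminus O_1|^{1/2},\qquad |O_2|\le16\delta^2C_1^2|Q_0|.$$
It follows that $|O_1\cup O_2|\le(1-1/(8C_1^2))|Q_0|$.

Suppose that $Q$ satisfies (3.2), lies in no stopping cube, and has $7Q\subset Q_0$. Then
$$\tfrac14|\gamma_Q|\le\gamma_Q(F_Q)\le[\Psi u-(\Psi u)_Q]_Q+[\Phi u-(\Phi u)_Q]_Q .$$
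By Lemma 2.2, these cubes contribute at most $C|Q_0|$. The cubes with $7Q\not\subset Q_0$ have total volume at most $C|Q_0|$. Repeating the argument in each stopping cube gives a geometric series, and (i) follows.

*Step 3. The matrices.* For each standard basis vector $p$, choose $u,q$ with
$$[\Psi u-p]_Q+[\Phi u-q]_Q\le\epsilon_Q. \tag{3.3}$$
Define $L_Qp=q$ and $\Theta_Q=JL_Q^*J$. Lemma 2.3 gives $\|Du\|_{L^2(\frac12Q)}\le C|Q|^{1/2}$. Testing $\Phi u-q$ against a bump function in $\frac12Q$, we get $|q|\le C$.

In the situation of (ii), we have $Q\subset7Q'$. The same argument, applied to the difference of the solutions chosen for $Q$ and $Q'$, proves (ii).

*Step 4. Proof of (iii).* Let $\mathcal L^*v=0$ in $3Q$, and let $p,q,u$ be as in (3.3). Put $y=(p_\parallel,q_\perp)$ and $\sigma=(q_\parallel,p_\perp)$. Then
$$\Phi^*v\cdot\overline{Jp}-\Psi^*v\cdot\overline{Jq}=Dv\cdot\overline{(\mathbf ADu-\sigma)}-\mathbf A^*Dv\cdot\overline{(Du-y)}. \tag{3.4}$$
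The left side is the component of $J(\Phi^*v-\Theta_Q\Psi^*v)$ in the direction $p$. We integrate the two terms on the right against $\eta$.

Write $u=u_{7Q}+y'\cdot(X-X_Q)+\tilde u$. Nečas's inequality for functions of mean zero gives
$$\|\tilde u\|_{L^2(7Q)}\le C\|\nabla\tilde u\|_{H^{-1}(7Q)}\le C\ell(Q)\epsilon_Q|Q|^{1/2}.$$
Testing $u-y_0$ against a bump function then gives $|u_{7Q}-y_0|\le C\epsilon_Q$. Thus $Du-y=D\tilde u+O(\epsilon_Q)$ pointwise. By the equation for $v$,
$$\int\eta\,\mathbf A^*Dv\cdot\overline{D\tilde u}=-\int\mathbf A^*Dv\cdot\overline{(0,\tilde u\nabla\eta)}.$$
So the second term of (3.4) has the required bound.

For the first term, put $\tilde v=v-v_{3Q}$ and write
$$\eta Dv=D(\eta\tilde v)+G,\qquad G=(\eta v_{3Q},-\tilde v\nabla\eta).$$
By the equation for $u$, the contribution of $D(\eta\tilde v)$ is $-\int\eta\tilde v\cdot\bar\sigma_0$. This is at most $C\ell(Q)|Q|^{1/2}\|Dv\|_{L^2(3Q)}$. Finally, $G\in H_0^1(3Q)$ and $\ell(Q)\|\nabla G\|\le C\|Dv\|_{L^2(3Q)}$, so (3.3) bounds the contribution of $G$. ∎

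## 4. Estimates for layer potentials

For $0\le\theta\le1$, let $\mathcal X_\theta$ be the space of fields $f=(D_\parallel w,g)\in L^2(\mathbb R^d)$ with
$$\|f\|^2_{\mathcal X_\theta}=\int\Big(1+\frac{|\tau|}{\langle\xi\rangle}\Big)^{2\theta}|\hat f|^2\,d\xi\,d\tau<\infty,$$
and let $\mathcal X=\mathcal X_{1/2}$. We regard $f(h)=f(\cdot,h)$ as a datum on $\{t=h\}$, and put
$$u_h=\mathcal C_hf(h),\qquad(\mathbf Ef)(h)=E_hf(h).$$
If $w\in H^1(\mathbb R^d)$, $H\in L^2(\mathbb R^d)$ and $D^*H=0$, then $\partial_tH_\perp=D_\parallel^*H_\parallel$. Consequently
$$\|(D_\parallel w,H_\perp)\|_{\mathcal X_1}\le C(\|Dw\|+\|H\|). \tag{4.1}$$

**Theorem 4.1 (Calderón projectors).** *Assume (1.1). For every $f\in\mathcal X$,*
$$\|\mathbf Ef\|_{\mathcal X}^2+\int_{\mathbb R}\|(Du_h)^*\|^2\,dh\le C\|f\|_{\mathcal X}^2,$$
*where the maximal function is taken in $\{t>h\}$, and $C=C(\mu,d,m)$.*

### 4.1. Bilinear estimates

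Let $S_{r,h}=\{h<t<h+30r\}$ and $0<\alpha<1$. For a solution $v\in H^1(S_{r,h})$, set
$$\|v\|_{r,h,\alpha}^2=\frac1r\int_h^{h+30r}\big(\|\Psi v\|^2+\|(r\Lambda)^{-\alpha}\Psi v\|^2\big)\,dt .$$

**Lemma 4.2.** *If $v$ is an $H^1$ solution in $O=\{t>h\}$ or in $O=\{t<h+30r\}$, then*
$$\|v\|^2_{r,h,\alpha}\le\frac Cr\int_O|Dv|^2\rho_{r,h}^{2\alpha-1}.$$

*Proof.* Only the frequencies with $r\langle\xi\rangle\le1$ need an argument. Use (2.3), with $I$ the interval of length $30/\langle\xi\rangle$ in $O$ adjacent to $\partial O$. Since $\int_I\rho_{r,h}^{1-2\alpha}\le C\langle\xi\rangle^{-1}(r\langle\xi\rangle)^{2\alpha-1}$, the Cauchy–Schwarz inequality gives
$$|\widehat{\Psi v}(\xi,t)|^2\le\frac Cr(r\langle\xi\rangle)^{2\alpha}\int_I\big(|\widehat{\Psi v}|^2+|\widehat{\Phi v}|^2\big)\rho_{r,h}^{2\alpha-1}\,dt'$$
for $h<t<h+30r$. It remains to integrate in $\xi$. ∎

**Lemma 4.3.** *Let $v_{r,h}$ be solutions in $S_{r,h}$, measurable in $h$, and put*
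$$\mathcal N^2=\sum_r\int\|v_{r,h}\|^2_{r,h,\alpha}\,dh .$$
*Let $k\in C_0^\infty(5,25)$ and $k_r=r^{-1}k(\cdot/r)$. For $F\in L^2(\mathbb R^d)$,*
$$\sum_r\int\Big|\int k_r(t-h)\langle P_rF,\Phi v_{r,h}\rangle\,dt\Big|\,dh\le C\mathcal N\|F\|, \tag{4.2}$$
$$\sum_r\int\Big|\int k_r(t-h)\langle F,Dv_{r,h}\rangle\,dt\Big|\,dh\le C\mathcal N\|F\|. \tag{4.3}$$
*If $\int k=0$, then also*
$$\sum_r\int\frac1r\Big|\int k_r(t-h)\,\omega(f(t),\Psi v_{r,h}(t))\,dt\Big|\,dh\le C\mathcal N\|f\|_{\mathcal X_{1-\alpha}}. \tag{4.4}$$

*Proof.* Write $v=v_{r,h}$ and $S=S_{r,h}$. Let $\{\chi_Q\}_{\ell(Q)=r}$ be a smooth partition of unity at scale $r$, with $\chi_Q\in C_0^\infty(3Q)$. If $3Q$ meets the support of $k_r(t-h)$, then $3Q\subset S$.

*Step 1. Proof of (4.2).* Put
$$a_Q=[F-F_Q]_Q+\epsilon_Q|F_Q|,\qquad a_r^2=\sum_{\ell(Q)=r}|Q|a_Q^2 .$$
Lemma 2.2, Theorem 3.1(i) and the dyadic Carleson embedding give $\sum_ra_r^2\le C\|F\|^2$. Hence any term bounded by
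$$\frac Cr\Big(\sum_{\ell(Q)=r,\ Q\subset S}|Q|a_Q^2\Big)^{1/2}\|Dv\|_{L^2(S)} \tag{4.5}$$
contributes at most $C\mathcal N\|F\|$ after integration in $h$ and summation in $r$.

On $3Q$ we have
$$|P_rF-F_Q|+r|\nabla P_rF|\le Ca_Q. \tag{4.6}$$
We replace $P_rF$ by $\sum\chi_QF_Q$ and apply Theorem 3.1(iii). Up to a term of the form (4.5), the inner integral in (4.2) becomes
$$\int k_r(t-h)\langle\tilde F_r,\Psi v\rangle\,dt,\qquad\tilde F_r=\sum_{\ell(Q)=r}\chi_Q\Theta_Q^*F_Q .$$
This is at most $Cr^{-1/2}\|(r\Lambda)^\alpha\tilde F_r\|_{L^2(S)}\|v\|_{r,h,\alpha}$. It remains to show that $\sum_r\|(r\Lambda)^\alpha\tilde F_r\|^2\le C\|F\|^2$.

For $Q,Q'$ as in Theorem 3.1(ii), we have $|F_Q-F_{Q'}|\le C(a_Q+a_{Q'})$. Therefore
$$|\Theta_Q^*F_Q-\Theta_{Q'}^*F_{Q'}|\le C(a_Q+a_{Q'}).$$
It follows that
$$\|\tilde F_R-\tilde F_{2R}\|+R\|\nabla(\tilde F_R-\tilde F_{2R})\|\le C(a_R+a_{2R}).$$
Also $\|\tilde F_1\|_{H^1}\le C\|F\|$. By interpolation and telescoping,
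$$\|(r\Lambda)^\alpha\tilde F_r\|\le Cr^\alpha\|F\|+C\sum_{R\ge r}(r/R)^\alpha a_R .$$
This is square summable, with the required bound.

*Step 2. Proof of (4.4).* Write $\omega(f,\Psi v)=\langle f,z\rangle$, where
$$z=\big(D_\parallel\Lambda^{-2}(\Psi v)_\perp,\,-v\big).$$
Then $\langle\xi\rangle|\hat z|=|\widehat{\Psi v}|$. By (2.2), we have $\|\partial_tz\|\le\|\Phi v\|$ and $\langle f,\partial_tz\rangle=\langle Jf,\Phi v\rangle$.

Let $z_0$ be the mean of $z$ over $h<t<h+30r$, and let $z_1=z-z_0$. Then
$$r^{-1}\|z_1\|_{L^2(S)}+\|\nabla z_1\|_{L^2(S)}\le C\|Dv\|_{L^2(S)}. \tag{4.7}$$
The contribution of $z_0$ is at most
$$C\Big\|(r\Lambda)^{\alpha-1}\int k_r(t-h)f(t)\,dt\Big\|\,\|v\|_{r,h,\alpha}.$$
This has the required sum, because $\int k=0$ implies
$$\sum_r|\hat k(\pm r\tau)|^2(r\langle\xi\rangle)^{2\alpha-2}\le C\big(|\tau|/\langle\xi\rangle\big)^{2-2\alpha}. \tag{4.8}$$

For $z_1$, define $a_Q$ with $F=f$, and split $f=(f-P_rf)+P_rf$. We have $\|f-P_rf\|_{H^{-1}(3Q)}\le Cr|Q|^{1/2}a_Q$. Testing against $\chi_Qk_r(t-h)z_1$ and using (4.7), we see that $f-P_rf$ gives a term of the form (4.5).

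Next write $k=\tilde k'$ with $\tilde k\in C_0^\infty(5,25)$. Integration by parts gives
$$\frac1r\int k_r\langle P_rf,z_1\rangle\,dt=-\int\tilde k_r\langle\partial_tP_rf,z_1\rangle\,dt-\int\tilde k_r\langle P_rJf,\Phi v\rangle\,dt .$$
The first term is of the form (4.5), by (4.6) and (4.7). The second is covered by (4.2).

*Step 3. Proof of (4.3).* By the Lax–Milgram lemma, $F=H+\mathbf A^*Dw$ with $D^*H=0$ and $\|H\|+\|Dw\|\le C\|F\|$. Put $f=(D_\parallel w,-H_\perp)$. The equations for $H$ and $v$ give
$$\int k_r(t-h)\langle F,Dv\rangle\,dt=-\frac1r\int(k')_r(t-h)\,\omega(f,\Psi v)\,dt .$$
Now (4.3) follows from (4.4) and (4.1). ∎

### 4.2. Square function estimates

Fix $\phi\in C_0^\infty(10,11)$ with $\int\phi=1$, and let $\phi_r=r^{-1}\phi(\cdot/r)$. Put $\psi_1^\pm=\phi$, and $\psi_r^\pm=\phi_r\pm\phi_{2r}$ for $r<1$. Then
$$\sum_{r\ge R}\psi_r^+*\psi_r^-=\phi_R*\phi_R. \tag{4.9}$$
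For $f\in\mathcal X$, define
$$v_{r,h}=\int\psi_r^-(h-h')\,u_{h'}\,dh'.$$
This is a solution in $\{t>h-10r\}$. For $\beta\in\{0,\beta_0\}$, put $\theta=(1-\beta)/2$ and
$$e_r(\beta)^2=\frac1r\int dh\int_{t>h}|Dv_{r,h}|^2\rho_{r,h}^{-\beta},\qquad e(\beta)^2=\sum_re_r(\beta)^2 .$$

**Lemma 4.4.** *We have $e(\beta)\le C\|f\|_{\mathcal X_\theta}$.*

*Proof.* The energy estimate gives $e_1(\beta)\le C\|f\|$. For $r<1$ we argue by duality. Let $G_{r,h}$ be supported in $\{t>h\}$, and solve $\mathcal L^*\tilde v_{r,h}=D^*G_{r,h}$. By (2.6),
$$\frac1r\int Dv_{r,h}\cdot\overline{G_{r,h}}=\frac1r\int\psi_r^-(h-t)\,\omega(f(t),\Psi^*\tilde v_{r,h}(t))\,dt .$$
Let $\alpha=1-\theta=(1+\beta)/2$. The function $\tilde v_{r,h}$ is an adjoint solution in $\{t<h\}$. Lemmas 4.2 and 2.1 therefore give
$$\|\tilde v_{r,h}\|^2_{r,h-30r,\alpha}\le\frac Cr\int|G_{r,h}|^2\rho_{r,h}^\beta .$$
The lemma follows from (4.4) for $\mathcal L^*$, with $k(s)=(\phi-\phi_2)(30-s)$. ∎

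Next, for $s\ge0$, define fields on $\mathbb R^d$ by
$$Z^s(x,t)=Du_{t-s}(x,t),\qquad Y_r^s(x,t)=\int\psi_r^+(t-s-h)Dv_{r,h}(x,t)\,dh .$$
Thus $Z^s$ records the gradients of all the potentials at distance $s$ from their hyperplanes. By (4.9), $Z^s=\sum_rY_r^s$ in $L^2(ds\,dX)$. Put
$$Y_r=Y_r^0,\qquad U_R=\sum_{r\ge R}Y_r .$$

**Lemma 4.5.** *For $\beta\in\{0,\beta_0\}$,*
$$\|Y_r\|+\|(r\Lambda)^{-\theta}Y_r^\Psi\|\le Ce_r(\beta), \tag{4.10}$$
$$\sum_R\frac1R\int_0^{30R}\|Z^s-U_R\|^2\,ds\le Ce(\beta)^2. \tag{4.11}$$
*Moreover, the series $T=\sum_rY_r$ and $T'=\sum_r(1-P_r)Y_r^\Phi$ converge in $L^2$, and*
$$\|T\|+\|T'\|\le Ce(\beta),\qquad T^\Psi=\mathbf Ef. \tag{4.12}$$

*Proof.* Lemma 4.2 gives $\int\|v_{r,h}\|^2_{r,h,\theta}\,dh\le Ce_r(\beta)^2$. This implies (4.10).

For $s\le r$, the smoothness of $\psi_r^+$ gives $\|Y_r^s-Y_r\|\le C(s/r)e_r(\beta)$. For $r<30R$, Fubini's theorem gives
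$$\frac1R\int_0^{30R}\|Y_r^s\|^2\,ds\le\frac CR\int dh\int_{0<t-h<CR}|Dv_{r,h}|^2\le C(r/R)^{1-\beta}e_r(\beta)^2 .$$
Hence the square root of the $R$-th term in (4.11) is at most
$$C\sum_r\min(r/R,R/r)^{1/4}e_r(\beta).$$
This proves (4.11).

By (4.2), (4.3) and duality, for any finite set of scales,
$$\Big\|\sum Y_r\Big\|^2+\Big\|\sum P_rY_r^\Phi\Big\|^2\le C\sum e_r(\beta)^2 .$$
This gives the convergence of both series and the bound in (4.12). Together with (4.11), it also gives
$$\frac1R\int_0^R\|Z^s-T\|^2\,ds\to0\qquad\text{as }R\to0. \tag{4.13}$$
Finally, $(Z^s)^\Psi(h+s)=\Psi u_h(h+s)$ tends to $E_hf(h)$ in $L^2(dh;W)$ as $s\to0$, by dominated convergence. Thus $T^\Psi=\mathbf Ef$. ∎

### 4.3. Traces and nontangential maximal functions

**Proof of Theorem 4.1.** We take $\beta=0$ throughout.

*Step 1.* We claim that
$$\|\mathbf Ef\|_{\mathcal X}\le Ce(0). \tag{4.14}$$
By (4.12), only the region $|\tau|\ge\langle\xi\rangle$ remains to be estimated. By (2.2),
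$$\partial_tY_r^\Psi=\Gamma Y_r^\Phi+r^{-1}\tilde Y_r^\Psi,$$
where $\tilde Y_r$ is defined like $Y_r$, with $r(\psi_r^+)'$ in place of $\psi_r^+$. The field $\tilde Y_r$ also satisfies (4.10). Therefore
$$\widehat{T^\Psi}=\frac{\widehat{\Gamma T'}}{i\tau}+\sum_rp_r\widehat{Y_r^\Psi}+\sum_r\frac{1-p_r}{ir\tau}\widehat{\tilde Y_r^\Psi}.$$
Multiply by $(|\tau|/\langle\xi\rangle)^{1/2}$. In the region under consideration, the first term is then at most $|\widehat{T'}|$. The two sums are at most
$$C\sum_r\min\Big(r|\tau|,\frac1{r|\tau|}\Big)^{1/2}(r\langle\xi\rangle)^{-1/2}\Big(|\widehat{Y_r^\Psi}|+|\widehat{\tilde Y_r^\Psi}|\Big).$$
The Cauchy–Schwarz inequality, (4.10) and (4.12) prove (4.14).

*Step 2.* The function $(Du_h)^*(x)$ is bounded by a constant times the supremum of the $L^2$ averages of $Du_h$ over the dyadic cubes $Q$, of any size, such that
$$7Q\subset\{0<t-h<30\ell(Q)\},\qquad\operatorname{dist}((x,h),Q)\le C\ell(Q).$$
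For the cubes with $\ell(Q)>1$, we replace the supremum by a square sum. They contribute at most
$$C\sum_{j\ge1}2^{-j}\int\|Du_h\|^2\,dh\le C\|f\|^2$$
to $\int\|(Du_h)^*\|^2\,dh$.

For $\ell(Q)=R\le1$, Lemma 2.3 bounds the average by $C[\Psi u_h]_Q$. This is at most a constant times
$$\Big(\frac1{|Q|}\int_{7Q}|Du_h-U_R|^2\Big)^{1/2}+[U_R^\Psi-T^\Psi]_Q+[T^\Psi-(T^\Psi)_Q]_Q+|(T^\Psi)_Q|.$$
The last term is at most $C\mathcal M(T)(x,h)$, where $\mathcal M$ is the Hardy–Littlewood maximal operator on $\mathbb R^d$.

For the other three terms we again replace the supremum by a square sum, and integrate in $(x,h)$. The first is then controlled by (4.11), and the third by Lemma 2.2. For the second, we use (2.7), (4.10) and $\langle R\zeta\rangle^{-1}\le C(R\langle\xi\rangle)^{-1/2}$ to get
$$\Big(\sum_{\ell(Q)=R}|Q|\,[U_R^\Psi-T^\Psi]_Q^2\Big)^{1/2}\le C\sum_{r<R}(r/R)^{1/2}e_r(0).$$
Altogether,
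$$\int\|(Du_h)^*\|^2\,dh\le C\big(\|f\|^2+e(0)^2\big).$$
Lemma 4.4 completes the proof. ∎

**Proof of Theorem 1.1.** Choose $\vartheta\in C_0^\infty(\mathbb R)$ equal to $1$ on $I$, with $\|\vartheta\|^2_{H^1}\le C|I|$. For $f_0=(D_\parallel w,g)\in L^2(\mathbb R^{d-1})$,
$$\|\vartheta(h)f_0(x)\|^2_{\mathcal X}\le C|I|\,\|f_0\|^2. \tag{4.15}$$
Apply Theorem 4.1 to this field. The estimate from below follows by reflection in $t$. ∎

## 5. $L^2$ boundary value problems

### 5.1. Rellich estimates

The first lemma needs no symmetry.

**Lemma 5.1.** *If $f\in\mathcal X$ and $\mathbf Ef=f$, then*
$$\|f\|_{\mathcal X}\le C\big(\|\pi f\|_{\mathcal X}+\|f\|\big).$$

*Proof.* We use the notation of Section 4.2, and claim that
$$e(0)\le C\big(\|\pi f\|_{\mathcal X}+\|f\|+e(\beta_0)\big). \tag{5.1}$$
By (4.14), $\|f\|_{\mathcal X}\le Ce(0)$. By Lemma 4.4 and Hölder's inequality, $e(\beta_0)\le C\|f\|^{\beta_0}\|f\|_{\mathcal X}^{1-\beta_0}$. So the lemma follows from (5.1) and Young's inequality.

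We have $e_1(0)\le C\|f\|$. For $r<1$, (2.5) gives
$$e_r(0)^2\le C\int\|(r\Lambda)^{-1/2}\pi\Psi v_{r,h}(h)\|^2\,dh .$$
The frequencies with $r\langle\xi\rangle>1$ contribute at most $Ce_r(\beta_0)^2$, by (2.3) with $|I|=1/\langle\xi\rangle$.

For the remaining frequencies, we integrate (2.2), starting from $\Psi u_{h'}(h'^+)=f(h')$. This gives
$$\Psi v_{r,h}(h)=(\psi_r^-*f)(h)+\Gamma\int_0^{22r}\big(k_{r,s}*(Z^s)^\Phi\big)(h)\,ds,\qquad k_{r,s}(t)=\psi_r^-(t+s)1_{t>0}.$$
The convolutions are in the last variable. By (4.8) with $\alpha=\frac12$, the first term contributes at most $C\|\pi f\|^2_{\mathcal X}$ in total.

The kernel $k_{r,s}$ has bounded $L^1$ norm and total variation at most $C/r$. Thus $|\hat k_{r,s}(\tau)|\le C(1+r|\tau|)^{-1}$. For $r\langle\xi\rangle\le1$,
$$\frac{(r\langle\xi\rangle)^{1/2}}{1+r|\tau|}\le Cm_r(\zeta),\qquad m_r=\min\Big(r\langle\zeta\rangle,\frac1{r\langle\zeta\rangle}\Big)^{1/2}.$$
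By (4.11), the second term therefore contributes at most
$$C\sum_R\frac1R\int_0^{22R}\|m_R\widehat{(Z^s)^\Phi}\|^2\,ds\le Ce(\beta_0)^2+C\sum_R\|m_R\widehat{U_R^\Phi}\|^2 .$$
Finally, write
$$U_R^\Phi=T'-\sum_{r<R}(1-P_r)Y_r^\Phi+\sum_{r\ge R}P_rY_r^\Phi .$$
We have
$$\sum_Rm_R^2\le C,\qquad m_R|1-p_r|\le C(r/R)^{1/2},\qquad m_R|p_r|\le C(R/r)^{1/2}.$$
By (4.10) and (4.12) with $\beta=\beta_0$, we obtain $\sum_R\|m_R\widehat{U_R^\Phi}\|^2\le Ce(\beta_0)^2$. This proves (5.1). ∎

**Lemma 5.2 (Rellich estimate).** *Suppose that $\mathbf A=\mathbf A^*$. If $f\in\mathcal X$ and $\mathbf Ef=f$, then $\|f\|_{\mathcal X}\le C\|\pi f\|_{\mathcal X}$.*

*Proof.* Since $\mathbf A$ is Hermitian, $\omega$ vanishes on pairs of Cauchy data of solutions in the same half-space. In particular, $\omega(\Psi u_h(h+R),f(h+R))=0$. Also $\omega(\Gamma F,f')=-\langle JF,f'\rangle$. Hence (2.2) gives
$$\omega(f(h),f(h+R))=\int_0^R\langle J\Phi u_h(h+s),f(h+R)\rangle\,ds .$$
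Integrate in $h$ and divide by $R$. By (4.13), the right side tends to $\int JT^\Phi\cdot\bar f$ as $R\to0$. With $f=(D_\parallel w,g)$, the real part of the left side equals
$$2\int\operatorname{Im}(\hat w\cdot\bar{\hat g})\,\frac{\sin R\tau}{R}\,d\zeta .$$
Since $\langle\xi\rangle|\hat w|=|\hat f_\parallel|$, it follows that
$$\Big|\operatorname{Re}\int T^\Phi_\parallel\cdot\bar f_\parallel-\operatorname{Re}\int T^\Phi_\perp\cdot\bar f_\perp\Big|\le2\|f_\parallel\|_{\mathcal X}\|f_\perp\|_{\mathcal X}.$$
Because $f=T^\Psi$, (2.1) shows that the sum of these two real parts is at least $\mu\|T\|^2$. One of them is at most $C\|f\|\|\pi f\|$. Therefore
$$\|f\|^2\le C\|\pi f\|_{\mathcal X}\|f\|_{\mathcal X}.$$
We conclude by Lemma 5.1 and Young's inequality. ∎

### 5.2. Invertibility

We say that $\mathbf A$ is *solvable in $\mathcal X$* if there is a bounded operator $\mathbf S:\pi\mathcal X\to\mathbf E\mathcal X$ with $\pi\mathbf S=I$. In that case $\mathcal C_h(\mathbf Sb)(h)$ is the $H^1$ solution in $\{t>h\}$ with $\pi\Psi u(h)=b(h)$. By Theorem 4.1, these solutions satisfy
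$$\int\|(Du_h)^*\|^2\,dh\le C\|\mathbf S\|^2\|b\|^2_{\mathcal X}. \tag{5.2}$$

**Proof of Theorem 1.2.** For fixed $f\in\mathcal X$, the field $\mathbf E_{\mathbf A}f$ is analytic in $\mathbf A$ with values in $L^2(dh;W)$. By Theorem 4.1, it is locally bounded in $\mathcal X$. Cauchy's estimate gives
$$\|\mathbf E_{\mathbf A}-\mathbf E_{\mathbf A'}\|_{\mathcal X\to\mathcal X}\le C\|\mathbf A-\mathbf A'\|_\infty .$$

Suppose that $\mathbf A$ is solvable in $\mathcal X$, and that $\|\mathbf A-\mathbf A'\|_\infty\|\mathbf S\|$ is small. Then
$$\pi\mathbf E_{\mathbf A'}\mathbf S=I+\pi(\mathbf E_{\mathbf A'}-\mathbf E_{\mathbf A})\mathbf S$$
is invertible. Hence $\mathbf A'$ is solvable in $\mathcal X$, with
$$\mathbf S'=\mathbf E_{\mathbf A'}\mathbf S\,(\pi\mathbf E_{\mathbf A'}\mathbf S)^{-1},\qquad\|\mathbf S'\|\le C\|\mathbf S\|.$$
In view of (5.2) and (4.15), it remains to show that $\mathbf A_0$ is solvable in $\mathcal X$, with a controlled norm.

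In case (ii), the operator taking the datum to the Cauchy data is independent of $h$. It is bounded on $W$ by (2.5), and on $L^2$ by hypothesis. It is therefore bounded on $\mathcal X=L^2(dh;L^2)\cap\dot H^{1/2}(dh;W)$. The same reasoning applies to the identity matrix, for which the Cauchy data are $(D_\parallel w,-\Lambda w)$.

In case (i), consider the Hermitian matrices $(1-s)I+s\mathbf A_0$ for $0\le s\le1$. Whenever one of them is solvable in $\mathcal X$, Lemma 5.2 gives $\|\mathbf S\|\le C(\mu,d,m)$. The perturbation argument thus advances in steps of a fixed size and reaches $s=1$. ∎

### 5.3. Bounded domains

To localize, we must handle families of solutions with no regularity in $h$. We expand them in solutions whose sources are independent of $h$.

Let $K_l=(-l,l)^d$ and $|h|<\frac12$. Let $\mathcal V_h=H_0^1(\{t>h\})$ for $(\mathbf R)$, and $\mathcal V_h=H^1(\{t>h\})$ for $(\mathbf N)$. We call $u\in H^1(K_l\cap\{t>h\})$ a *null solution in $K_l$* if $\eta u\in\mathcal V_h$ for all $\eta\in C_0^\infty(K_l)$, and $\int\mathbf ADu\cdot\overline{D\phi}=0$ for all $\phi\in\mathcal V_h$ with compact support in $K_l$.

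**Lemma 5.3 (localization).** *Let $\mathbf A$ be solvable in $\mathcal X$. If $u_h$ are null solutions in $K_4$ with $H^1$ norm at most $1$, then*
$$\int_{|h|<1/2}\|(1_{K_1}Du_h)^*\|^2\,dh\le C(\mu,d,m,\|\mathbf S\|).$$

*Proof.* For $F\in L^2(\mathbb R^d)$, let $\mathcal G_hF\in\mathcal V_h$ be the solution of
$$\int_{t>h}(\mathbf ADu-F)\cdot\overline{D\phi}=0\qquad\text{for all }\phi\in\mathcal V_h .$$

*Step 1.* If $F$ is independent of $h$ and vanishes in $K_2$, then
$$\int_{|h|<1/2}\|(1_{K_1}D\mathcal G_hF)^*\|^2\,dh\le C\|F\|^2. \tag{5.3}$$
Indeed, let $\mathcal Lv=D^*F$ in $\mathbb R^d$, and put $H=\mathbf ADv-F$. Then $v-\mathcal G_hF$ is the solution in $\{t>h\}$ with datum $\pi(D_\parallel v,H_\perp)(h)$. It is controlled by (5.2) and (4.1).

For $v$ itself, Meyers' interior estimate [9] gives $\|Dv\|_{L^p(K_1)}\le C\|F\|$ for some $p>2$. The square of $(1_{K_1}Dv)^*$ is at most $C\mathcal M(1_{K_1}|Dv|^2)(x,h)$. This function is in $L^{p/2}$ and decays like $|x|^{-d}$, so its integral over $|h|<\frac12$ is at most $C\|F\|^2$. This proves (5.3).

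*Step 2.* Let $l_j=3+2^{-j}$ and $u^0=u_h$. Suppose that $u^j$ is a null solution in $K_{l_j}$ with $H^1$ norm at most $n_j$. Choose $\eta\in C_0^\infty(K_{l_j})$ equal to $1$ on $K_{(l_j+l_{j+1})/2}$, with $|\nabla^i\eta|\le C2^{ij}$ for $i\le2$. Then
$$\eta u^j=\mathcal G_h\big[\mathbf A(0,a')+(a_0,0)\big],\qquad a'=u^j\nabla\eta,\quad a_0=-\nabla\eta\cdot(\mathbf ADu^j)'.$$
Here $\|a'\|_{H^1(t>h)}+\|a_0\|\le C4^jn_j$. We extend functions on $\{t>h\}$ by zero.

Let $\mathsf E_j$ be the averaging operator on the dyadic cubes of side $s_j=2^{-8j-3}$. By the Poincaré and trace inequalities,
$$\|\phi-\mathsf E_j\phi\|\le Cs_j^{1/2}\|\phi\|_{H^1(t>h)}.$$
Define
$$u^{j+1}=\mathcal G_h\big[\mathbf A(0,a'-\mathsf E_ja')+(a_0-\mathsf E_ja_0,0)\big].$$
This is a null solution in $K_{l_{j+1}}$. We apply the last inequality to $a'$, and by duality to $a_0$. It shows that we may take $n_{j+1}=C4^{-j}n_j$.

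In $K_3\cap\{t>h\}$, we have
$$u^j-u^{j+1}=\sum_ic_{ji}(h)\,\mathcal G_hF_{ji}.$$
The sum has at most $Cs_j^{-d}$ terms, and $|c_{ji}(h)|\le C4^jn_j$. The fields $F_{ji}$ come from the normalized indicator functions of the grid cubes in $K_4\setminus K_3$. They are independent of $h$, vanish in $K_3$, and satisfy $\|F_{ji}\|\le C$.

Since $n_j$ decays faster than any exponential, $\sum_js_j^{-d}4^jn_j\le C$. The lemma follows from (5.3) and Minkowski's inequality. ∎

**Proof of Theorem 1.3.** By covering the unit ball and translating the coefficients, it suffices to integrate over a small ball $|z|<c_0$.

Take a chart centered at a boundary point, in which $\Omega=\{t>\varphi(x)\}$. For small $l>0$, write $z=(z',lh)$, fix $z'$, and use the change of variables
$$(x,t)\mapsto(z'+lx,\ \varphi(lx)+lt).$$
In $K_5$, the domain $\Omega+z$ becomes $\{t>h\}$. Neither the new coefficients nor the new datum depend on $h$. The leading matrix is elliptic with a constant $\mu'=\mu'(\mu,M)$, and its skew-Hermitian part is $O(\epsilon_0)$. The lower order coefficients are $O(\kappa l)$.

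Add to the form the term
$$\gamma\int\operatorname{div}_x(x\,u\cdot\bar\phi)=\gamma\int\Big((d-1)\,u\cdot\bar\phi+(x\cdot\nabla_xu)\cdot\bar\phi+u\cdot\overline{x\cdot\nabla_x\phi}\Big),\qquad\gamma=\frac{\mu'}{64}.$$
It vanishes for test functions supported in $K_4$, so it changes neither the equation nor the boundary condition there. For $l$ small, the resulting matrix $\mathbf A$ satisfies (1.1) in $K_4$, with a constant depending only on $\mu,d,M$. Set $\mathbf A=I$ outside $K_4$. Then
$$\|\mathbf A-\mathbf A^*\|_\infty\le C(\epsilon_0+\kappa l).$$
By Section 5.2, $\mathbf A$ is solvable in $\mathcal X$ when $\epsilon_0$ and $l$ are small.

Cut off the datum so that it is unchanged in $K_4$, and solve the half-space problems with this datum. These solutions are controlled by Theorem 1.2. Their differences from $u_z$ are null solutions in $K_4$, and are controlled by Lemma 5.3. Integrating in $z'$, we obtain the required estimate for $1_{K_1}Du_z$.

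Finitely many such charts cover a boundary layer of fixed width, for all $|z|<c_0$. The rest of the maximal function involves only points at a fixed distance from the boundary, and is bounded by $C\|u_z\|_{H^1}$. Finally, under (1.1) the energy estimate gives $\|u_z\|_{H^1}\le C\|b\|_\partial$. ∎

### 5.4. Homogenization

**Proof of Corollary 1.4.** Take expectations in the relevant theorem. By stationarity, the expectation of the integrand is independent of $h$, or of $z$. ∎

**Proof of Corollary 1.5.** It suffices to estimate $u_0$. By periodicity and the averaged estimate, there is $h\in(-\varepsilon,0)$ with $\|(Du_h)^*\|\le C\|b\|_\partial$. For a layer potential, we choose $h$ so that this holds from both sides. In particular,
$$\int_{|t-h|<2\varepsilon}|Du_h|^2\le C\varepsilon\|b\|_\partial^2,$$
where the integral is taken over the domain of $u_h$. By (2.4),
$$\|\Psi u_h(0)-\Psi u_h(h^+)\|_W^2\le C\varepsilon\|b\|^2_\partial .$$
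For $(\mathbf R)$ and $(\mathbf N)$, (2.5) now gives
$$\|D(u_0-u_h)\|^2_{L^2(t>0)}\le C\varepsilon\|b\|^2_\partial. \tag{5.4}$$

For a layer potential, consider the function equal to $u_h$ for $t>0$ and to $u_h(x,t-\varepsilon)$ for $t<0$. By periodicity, it is a solution off $\{t=0\}$. By (2.4), its jump differs from that of $u_0$ by at most $C\varepsilon^{1/2}\|b\|_\partial$ in $W$. Hence (5.4) holds in this case too.

Finally, $\|(F)^*_\varepsilon\|^2\le C\varepsilon^{-1}\|F\|^2_{L^2(t>0)}$ for every $F$. Moreover, the large-scale maximal function of $Du_h$ relative to $\{t=0\}$ is bounded in $L^2$ by $C\|(Du_h)^*\|$. The corollary follows from (5.4). ∎
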